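\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Pp}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Asymptotic existence of Hadamard matrices]
{Clifford twisting and the asymptotic existence of Hadamard matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every positive integer $m$ there is a Hadamard matrix of
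order $2^tm$ with $t\le(\log\log m)^{1+o(1)}$. The earlier bounds on $t$ valid
for all odd $m$ are linear in $\log m$. The matrices are obtained from
paraunitary matrices with coefficients $\pm1$, whose lengths we add by
tensoring with a Clifford algebra. Applications are given to the gaps between
Hadamard orders and to the maximal determinant problem.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{}

A Hadamard matrix of order $n$ is an $n\times n$ matrix $H$ with entries $\pm1$
such that $HH^T=nI$. It is conjectured that one exists whenever $4$ divides $n$
(cf. Hadamard \cite{Had} and Paley \cite{Pal}). The strongest results which
reach every odd part $m$ of the order are asymptotic: there is a Hadamard matrix
of order $2^tm$ as soon as
$$t\ge a+b\log m,$$
for suitable constants $a$ and $b$. (All logarithms are to base $2$.) Seberry
\cite{Seb} proved this with $b=2$. The constant was lowered to $2/3$ by Craigen
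\cite{Cr}, to $3/8$ by Craigen-Holzmann-Kharaghani \cite{CHK}, to $1/5$ by
Livinskyi \cite{Liv}, and to $3/20$ by Du-Jiang \cite{DJ}. The last value is the
best one known to us.

De Launey \cite{dL} showed that any $b>0$ will do for a set of odd $m$ of
positive density. This leaves open the problem of whether $b$ can be made
arbitrarily small for \emph{all} $m$, that is, whether $t=o(\log m)$ suffices.

We solve this problem, with room to spare. Let $\log^*m$ be the number of times
the logarithm must be applied to $m$ to reach a number at most $1$. We show that
for an absolute constant $C$ and every $m\ge3$, a Hadamard matrix of order
$2^tm$ exists whenever
\begin{equation}\label{eq:main}
t\ \ge\ C^{\log^*m}\,\log\log m .
\end{equation}

The algebraic idea has a parallel in Wang's work \cite{W} on the double affine Hecke
algebras of the spin symmetric group. There a family of commuting generators is
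traded for an anticommuting one by tensoring with a Clifford algebra. Nothing is
lost in the trade, since the Clifford algebra is a simple superalgebra. We make
a similar trade for matrices of polynomials, where the Clifford factor costs only
a power of $2$ in the size.

Anticommuting matrices are an old tool in the construction of Hadamard matrices
(see \cite{GS, Seb, Cr}). They are usually attached to commuting circulants, one
generator to each. The new feature here is that the objects being twisted are
noncommuting matrices, and that the result is an object of the same kind. Hence
the twist can be iterated and interleaved with multiplication.

\subsection{}

In Section~\ref{sec:comp} we recall the complementary matrices of size $k$ and
length $m$, known in the theory of sequences as complete complementary codes
(see Golay \cite{Gol}, Tseng-Liu \cite{TL} and Suehiro-Hatori \cite{SH}). Such a
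matrix yields a Hadamard matrix of order $km$. Two of them, of size $k$ and
lengths $m$ and $n$, can be multiplied to give one of size $k$ and length $kmn$.

The Clifford twist is carried out in Section~\ref{sec:twist}. We let one
complementary matrix act on a Clifford algebra from the left and another from
the right, and then turn these two commuting operators into anticommuting ones.
The outcome is a sum rule
$$(k,m),\ (k,n)\ \longmapsto\ (2k^2,\,m+n)$$
for pairs of size and length, valid when $k$ is a power of $2$. Its proof rests
on the two descriptions of the Clifford algebra, as a twisted group algebra and
as a full matrix algebra.

Section~\ref{sec:smooth} supplies the arithmetic input: every integer up to $N$
is a sum of boundedly many integers whose prime factors are at most a fixed
power of $\log N$. Sharper results of this kind are due to Harper \cite{Har} and
Drappeau-Shao \cite{DS}. We include a short proof of the weak form that we need.

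In Section~\ref{sec:main} the sum rule and the product rule are combined into a
recursion, from which \eqref{eq:main} follows. We deduce that the gap between
consecutive Hadamard orders near $n$ is at most $(\log n)^{C^{\log^*n}}$, and we
give the resulting lower bound for the maximal determinant of a $\pm1$ matrix of
any order.

\subsection{}

Our method does not give a bounded value of $t$, and so it does not prove the
Hadamard conjecture. The constants are large, and no new matrices of small order
are claimed. The factor $\log\log m$ in \eqref{eq:main} has a single source,
which is explained in Remark~\ref{rem:source}.

\section{The complementary matrices}\label{sec:comp}
\subsection{The definition}

For a matrix $F=F(z)$ over $\R[z,z^{-1}]$ we set $F^*=F(z^{-1})^T$.

\begin{definition}
A {\em complementary matrix} of size $k$ and length $m$ is a matrix polynomial
$$F(z)=F_0+F_1z+\cdots+F_{m-1}z^{m-1},$$
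where each $F_a$ is a $k\times k$ matrix with entries $\pm1$, such that
\begin{equation}\label{eq:para}
FF^*=F^*F=km\,I.
\end{equation}
\end{definition}

Since $F$ is a square matrix over a domain, either equation in \eqref{eq:para}
implies the other. The matrix
$H_2=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ is
complementary of size $2$ and length $1$.

\begin{lemma}\label{lem:basic}
Let $F$ be a complementary matrix of size $k$ and length $m$.
\begin{enumerate}
\item There is a Hadamard matrix of order $km$.
\item There is a complementary matrix of size $2k$ and length $m$.
\item If $k$ is even, there is a complementary matrix of size $k$ and length $2m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\pi$ be the permutation matrix of an $m$-cycle. The supports of
$\pi^0,\ldots,\pi^{m-1}$ partition the $m\times m$ array, so
$H=\sum_aF_a\otimes\pi^a$ has entries $\pm1$. As $\pi^T=\pi^{-1}$, the
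substitution $z\mapsto\pi$ in \eqref{eq:para} gives $HH^T=km\,I$.

(2) Take $H_2\otimes F$.

(3) Let $F'$ and $F''$ be the upper and lower halves of $F$. The matrix with
halves $F'+z^mF''$ and $F'-z^mF''$ has the required coefficients. It equals
$(H_2\otimes I_{k/2})\,\mathrm{diag}(I_{k/2},z^mI_{k/2})\,F$, and so it
satisfies \eqref{eq:para} with $2m$ in place of $m$.
\end{proof}

\subsection{The product rule}

The following construction is standard (cf. \cite{TL, SH}).

\begin{proposition}\label{prop:product}
If there are complementary matrices of size $k$ and lengths $m$ and $n$, then
there is one of size $k$ and length $kmn$.
\end{proposition}

\begin{proof}
Call the two matrices $F$ and $G$, and index rows and columns by
$0,\ldots,k-1$. Put $D(z)=\mathrm{diag}(1,z,\ldots,z^{k-1})$ and
$$K(z)=F(z)\,D(z^m)\,G(z^{km}).$$
Then $KK^*=km\cdot kn\,I$. Each exponent in $[0,kmn)$ is uniquely of the form
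$a+mc+kmb$ with $0\le a<m$, $0\le c<k$ and $0\le b<n$. Its coefficient in the
entry $K_{ij}$ is $(F_a)_{ic}(G_b)_{cj}=\pm1$.
\end{proof}

\section{The Clifford twist}\label{sec:twist}
\subsection{The Clifford algebra $\Cl_{2t}$}

Let $\Cl_{2t}$ be the real algebra generated by $c_1,\ldots,c_{2t}$ with the
relations
$$c_i^2=(-1)^{i+1},\qquad c_ic_j=-c_jc_i\quad(i\neq j).$$
It is spanned by the $4^t$ ordered monomials $c_S$, where
$S\subset\{1,\ldots,2t\}$. Put
$$\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_2=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\sigma_3=\sigma_1\sigma_2=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
We let $\Cl_{2t}$ act on $(\R^2)^{\otimes t}$ by
$$c_{2i-1}\mapsto\sigma_3^{\otimes(i-1)}\otimes\sigma_1\otimes I_2^{\otimes(t-i)},
\qquad
c_{2i}\mapsto\sigma_3^{\otimes(i-1)}\otimes\sigma_2\otimes I_2^{\otimes(t-i)}.$$

\begin{lemma}\label{lem:bases}
Let $k=2^t$. This action identifies $\Cl_{2t}$ with the algebra $M_k(\R)$. Each
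$c_S$ is a signed permutation matrix, and
$\tr(c_S^Tc_{S'})=k\,\delta_{S,S'}$.
\end{lemma}

\begin{proof}
The product $c_{2i-1}c_{2i}$ acts as $\sigma_3$ in the $i$th factor alone. Hence
the $4^t$ monomials act, up to sign, as the $4^t$ tensor words in
$I_2,\sigma_1,\sigma_2,\sigma_3$. These four matrices are signed permutation
matrices, and they are orthogonal for the trace form, of squared norm $2$.
\end{proof}

Thus $\Cl_{2t}$ has two orthogonal bases, the monomials and the matrix units.

\subsection{From commuting to anticommuting operators}

In $\Cl_4$ put $a_i=\frac12(c_{2i-1}-c_{2i})$ for $i=1,2$. Then
$a_i^T=\frac12(c_{2i-1}+c_{2i})$, and
$$a_i^2=0,\qquad a_ia_i^T+a_i^Ta_i=1,$$
while $a_1,a_1^T$ anticommute with $a_2,a_2^T$. The first standard basis vector
$e$ of $\R^2\otimes\R^2$ is killed by $a_1$ and $a_2$. The vectors
$e,\ a_1^Ta_2^Te,\ a_1^Te,\ a_2^Te$ are orthonormal.

\begin{lemma}\label{lem:twist}
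Let $\lambda,\rho$ be square matrices of the same size over $\R[z,z^{-1}]$ such
that $\lambda,\lambda^*$ commute with $\rho,\rho^*$. Assume that
$\lambda\lambda^*=\lambda^*\lambda=\alpha I$ and
$\rho\rho^*=\rho^*\rho=\beta I$ with $\alpha,\beta\in\R$. Then
$$\Xi=\begin{pmatrix}\lambda&-\rho^*\\ \rho&\lambda^*\end{pmatrix}
\qquad\text{satisfies}\qquad \Xi^*\Xi=(\alpha+\beta)I.$$
\end{lemma}

\begin{proof}
Consider the self-adjoint operators
$$\xi_1=a_1^T\otimes\lambda+a_1\otimes\lambda^*,\qquad
\xi_2=a_2^T\otimes\rho+a_2\otimes\rho^*.$$
Their Clifford factors anticommute and their other factors commute, so
$\xi_1\xi_2=-\xi_2\xi_1$. Moreover $\xi_1^2=\alpha$ and $\xi_2^2=\beta$. Hence
$\xi=\xi_1+\xi_2$ satisfies $\xi^*\xi=\alpha+\beta$. For any column vector $v$
we have
\begin{align*}
\xi(e\otimes v)&=a_1^Te\otimes\lambda v+a_2^Te\otimes\rho v,\\
\xi(a_1^Ta_2^Te\otimes v)&=-a_1^Te\otimes\rho^*v+a_2^Te\otimes\lambda^*v.
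\end{align*}
So $\Xi$ is the matrix of the restriction of $\xi$ to the even part.
\end{proof}

\begin{remark}
The passage from $\lambda,\rho$ to $\xi_1,\xi_2$ plays the role of the passage
from the commuting $x_i$ to the anticommuting $c_ix_i$ in \cite[Section~4]{W}.
The matrix $\Xi$ itself is classical. It occurs in Golay's construction
\cite{Gol} and in the product of graded Clifford modules \cite{ABS}.
\end{remark}

\subsection{The sum rule}

Two complementary matrices do not commute in general. We make them commute by
viewing $\Cl_{2t}$ as a bimodule over itself. The coefficients $\pm1$ are then
preserved by using one basis of $\Cl_{2t}$ in the source and the other basis in
the target.

\begin{theorem}\label{th:sum}
Let $k=2^t$. If there are complementary matrices of size $k$ and lengths $m$ and
$n$, then there is one of size $2k^2$ and length $m+n$.
\end{theorem}

\begin{proof}
Call the two matrices $F$ and $G$. By Lemma~\ref{lem:bases} they are elements of
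$\mathcal A=\Cl_{2t}\otimes\R[z,z^{-1}]$. Equip $\mathcal A$ with the form
$\tr(U^*V)$, for which the matrix units are an orthonormal basis over
$\R[z,z^{-1}]$. Define operators on $\mathcal A$ by
$$\lambda(U)=FU,\qquad\rho(U)=z^mUG.$$
Their adjoints are $\lambda^*(U)=F^*U$ and $\rho^*(U)=z^{-m}UG^*$. Left and
right multiplications commute, so Lemma~\ref{lem:twist} applies with
$\alpha=km$ and $\beta=kn$. Put $d=m+n-1$, and consider the operator
$$W=\begin{pmatrix}1&1\\1&-1\end{pmatrix}\,\Xi\,
\begin{pmatrix}1&0\\0&z^d\end{pmatrix}
=\begin{pmatrix}\lambda+\rho&z^d(\lambda^*-\rho^*)\\
\lambda-\rho&-z^d(\lambda^*+\rho^*)\end{pmatrix}$$
on $\mathcal A\oplus\mathcal A$. It satisfies $W^*W=2k(m+n)$.

Let $K$ be the $2k^2\times2k^2$ matrix of $W$ with respect to the monomials
$c_S$ in both summands of the source and the matrix units in both summands of
the target. The monomials are orthogonal of squared norm $k$, and therefore
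$$K^*K=2k^2(m+n)\,I.$$

It remains to examine the entries of $K$. Up to sign, they are the entries of
the matrices
\begin{align*}
(\lambda\pm\rho)(c_S)&=Fc_S\pm z^mc_SG,\\
z^d(\lambda^*\pm\rho^*)(c_S)&=z^{m+n-1}F^*c_S\pm z^{n-1}c_SG^*.
\end{align*}
Multiplication by $c_S$ only permutes rows or columns and changes signs. In the
first line the two terms occupy the exponents $0,\ldots,m-1$ and
$m,\ldots,m+n-1$. In the second line they occupy $n,\ldots,m+n-1$ and
$0,\ldots,n-1$. Hence in each entry of $K$ the powers $z^0,\ldots,z^{m+n-1}$
have coefficient $\pm1$, and no other power occurs.
\end{proof}

\begin{example}
For $k=1$ and $F=G=1$ we obtain
$K=\left(\begin{smallmatrix}1+z&z-1\\1-z&-z-1\end{smallmatrix}\right)$, whose
first column is the Golay pair of length $2$.
\end{example}

\subsection{The exponent $\tau(m)$}

Denote by $\tau(m)$ the least $t\ge0$ for which there is a complementary matrix
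of size $2^t$ and length $m$. By Lemma~\ref{lem:basic}~(2), one then exists for
every $t\ge\tau(m)$. For an integer $L\ge1$ we set
$$T(L)=1+\max\{\tau(m)\mid 1\le m<2^L\}.$$

\begin{corollary}\label{cor:sum}
\begin{enumerate}
\item If $\tau(m_i)\le t$ for $1\le i\le r$, then
$$1+\tau(m_1+\cdots+m_r)\le2r(t+1).$$
\item We have $T(L)\le4L$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Theorem~\ref{th:sum} gives $1+\tau(m+n)\le2\max\{1+\tau(m),1+\tau(n)\}$.
Split the sum into two halves and repeat. After $\lceil\log r\rceil$ steps we
reach the bound $2^{\lceil\log r\rceil}(t+1)$.

(2) Lemma~\ref{lem:basic}~(3), applied repeatedly to $H_2$, shows that
$\tau(2^j)\le1$ for all $j$. Now apply (1) to the binary expansion of $m$.
\end{proof}

\section{The sums of smooth numbers}\label{sec:smooth}
\subsection{A basis of bounded order}

A positive integer is {\em $y$-smooth} if it has no prime factor greater than
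$y$.

\begin{proposition}\label{prop:smooth}
There are absolute constants $h$ and $A\ge8$ with the following property. If
$L\ge1$ is an integer and $y\ge(2L)^A$, then every positive integer up to $2^L$
is a sum of at most $h$ $y$-smooth numbers.
\end{proposition}

The proof is given at the end of this section. It uses the customary bilinear
method for exponential sums over smooth numbers (compare \cite{Har, DS}). We
take $A$ sufficiently large, so that $y\ge2^A$ is large as well. All implied
constants are absolute. We write $\mathbf e(x)=\exp(2\pi ix)$, and $\|x\|$ is
the distance from $x$ to the nearest integer.

\subsection{A random smooth number}

Put $P=y^{1/20}$. The $L$ intervals $[P(1+1/L)^i,P(1+1/L)^{i+1}]$ with
$0\le i<L$ cover $[P,2P]$. By Chebyshev's estimate one of them, say
$[R,R(1+1/L)]$ with $P\le R\le3P$, contains $\gg P/(L\log P)$ primes. Let $\Pp$
be the set of primes in this interval. Since $L\le P^{20/A}$ and $A$ is large,
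we have
\begin{equation}\label{eq:primes}
\frac{L+21}{|\Pp|}\le R^{-0.99},\qquad R^{19}\le y\le R^{20}.
\end{equation}
A product of $r\le L$ elements of $\Pp$ lies in $[R^r,3R^r]$.

\begin{lemma}\label{lem:div}
Let $w$ be a product of at most $L$ independent, uniformly distributed elements
of $\Pp$. Then $\Prob(d\mid w)\le3d^{-0.99}$ for every integer $d\ge1$.
\end{lemma}

\begin{proof}
The probability is zero unless $d$ is a product of $r\le L$ elements of $\Pp$.
In that case there are at most $L^r$ ways to assign the prime factors of $d$ to
distinct factors of $w$. So the probability is at most
$(L/|\Pp|)^r\le R^{-0.99r}$. Finally $d\le3R^r$.
\end{proof}

Fix a real number $X$ with $y\le X\le2^L$. Choose $j\ge0$ such that $U=X/R^j$
lies in $(y/R,y]$. Then $j\le L$ and $R^{18}<U\le R^{20}$. Let $u$ be uniform in
$\{1,\ldots,\lfloor U\rfloor\}$ and let $p_1,\ldots,p_j$ be uniform in $\Pp$,
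all independent. The random integer
$$s=u\,p_1\cdots p_j$$
is $y$-smooth and at most $3X$. We set $\phi(\alpha)=\E\,\mathbf e(\alpha s)$.

\subsection{The exponential sum}

By Dirichlet's theorem every real $\alpha$ can be written as
$$\alpha=\frac aq+\theta,\qquad \gcd(a,q)=1,\quad 1\le q\le\sqrt X,\quad
|\theta|\le\frac1{q\sqrt X}.$$
Put $Q=q(1+X|\theta|)$, so that $Q\le2\sqrt X$. We shall use the following
observation. If $n$ is an integer and $|\theta n|\le1/(2q)$, then
\begin{equation}\label{eq:dich}
\|\alpha n\|\ge\frac1{2q}\quad\text{if }q\nmid n,\qquad\qquad
\|\alpha n\|=|\theta n|\quad\text{if }q\mid n.
\end{equation}

\begin{lemma}\label{lem:weyl}
We have $|\phi(\alpha)|\ll Q^{-1/30}$.
\end{lemma}

\begin{proof}
Suppose first that $Q^{3/2}\le U$. Put $w=p_1\cdots p_j$, so that
$X/U\le w\le3X/U$. Summing the geometric series in $u$ gives
$$|\phi(\alpha)|\le\E\min\Big\{1,\frac1{U\|\alpha w\|}\Big\}.$$
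We have $|\theta w|\le3Q/(qU)\le1/(2q)$, since $U/Q\ge U^{1/3}\ge6$. So
\eqref{eq:dich} applies. If $q\nmid w$, the minimum is at most
$2q/U\le2Q^{-1/2}$. If $q\mid w$, it is at most $2/(1+X|\theta|)$, and this case
has probability at most $3q^{-0.99}$ by Lemma~\ref{lem:div}. Hence
$|\phi(\alpha)|\ll Q^{-1/2}$.

Now suppose that $Q^{3/2}>U$, so that $Q>R^{12}$. Let $i\ge1$ be the least
integer with $M:=UR^i\ge Q^{3/2}$. Let $i'$ be the greatest integer with
$M':=R^{i'}\le Q^{1/5}$. Then
$$M<RQ^{3/2},\qquad R^i\le Q^{3/2},\qquad M'>Q^{1/5}/R>Q^{1/10}.$$
Moreover $MM'<Q^{1.8}\le X$, and so $i+i'\le j$. We factor $s=s_1s_2s_3$ with
$$s_1=u\,p_1\cdots p_i,\qquad s_2=p_{i+1}\cdots p_{i+i'},\qquad
s_3=p_{i+i'+1}\cdots p_j.$$
Thus $s_1\le3M$, $M'\le s_2\le3M'$ and $X/(MM')\le s_3\le3X/(MM')$.

An integer $n\le3M\le R^{i+21}$ has at most $i+21$ prime factors in $\Pp$. It
therefore arises as $s_1$ from at most $(i+21)^i$ tuples $(u,p_1,\ldots,p_i)$.
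By \eqref{eq:primes},
$$\Prob(s_1=n)\le\frac{2R^{-0.99i}}U=\frac{2R^{0.01i}}M\le\frac{2Q^{0.015}}M.$$
Let $s_2'$ be an independent copy of $s_2$, and put $\nu=s_2-s_2'$. The
Cauchy-Schwarz inequality and the geometric series in $n$ give
\begin{align}
|\phi(\alpha)|^2&\le\frac{2Q^{0.015}}M\;\E_{s_3}\sum_{1\le n\le3M}
\big|\E_{s_2}\,\mathbf e(\alpha ns_2s_3)\big|^2\nonumber\\
&\ll Q^{0.015}\;\E\min\Big\{1,\frac1{M\|\alpha\nu s_3\|}\Big\}.\label{eq:cs}
\end{align}
Here $|\nu|\le3M'$, and hence $|\theta\nu s_3|\le9Q/(qM)\le1/(2q)$. So
\eqref{eq:dich} applies to $\nu s_3$. We split the last expectation into three
parts.
\begin{enumerate}
\item The event $\nu=0$ has probability at most $3(M')^{-0.99}\le3Q^{-0.099}$,
by Lemma~\ref{lem:div}.
\item If $q\nmid\nu s_3$, the minimum is at most $2q/M\le2Q^{-1/2}$.
\item Let $\nu\neq0$ and $q\mid\nu s_3$. If $X|\theta|\ge Q^{1/2}$, the minimum
is at most $M'/(X|\theta|)\le Q^{-0.3}$. Otherwise $q\ge Q^{1/2}/2$, and $s_3$
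is divisible by $q/\gcd(q,\nu)\ge Q^{0.3}/6$. For each fixed $\nu$ this has
probability $\ll Q^{-0.29}$, by Lemma~\ref{lem:div}.
\end{enumerate}
Now \eqref{eq:cs} yields $|\phi(\alpha)|^2\ll Q^{-0.084}$, which suffices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
Let $S$ be the sum of $45$ independent copies of $s$. By Parseval's identity and
Lemma~\ref{lem:weyl},
$$\sum_n\Prob(S=n)^2=\int_0^1|\phi(\alpha)|^{90}\,d\alpha
\ll\sum_{q\ge1}q\int_\R\frac{d\theta}{q^3(1+X|\theta|)^3}\ll\frac1X.$$
By the Cauchy-Schwarz inequality, $S$ takes $\gg X$ distinct values. All of them
are at most $135X$.

Let $\mathcal B$ consist of the sums of at most $45$ $y$-smooth numbers together
with all integers greater than $2^L$. We claim that $|\mathcal B\cap[1,x]|\gg x$
for every integer $x\ge1$. For $x<135y$ this holds because all integers up to
$y$ are $y$-smooth. For $135y\le x\le2^L$ it follows from the above with
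$X=x/135$. For $x>2^L$ it follows from the case $x=2^L$.

Schnirelmann's theorem (see \cite[Chapter~7]{Na}) states that if
$|\mathcal B\cap[1,x]|\ge\delta x$ for all integers $x\ge1$, where $\delta>0$,
then every positive integer is a sum of at most $h(\delta)$ elements of
$\mathcal B$. The integers greater than $2^L$ cannot occur in such a
representation of a number up to $2^L$. This proves the proposition, with
$h=45\,h(\delta)$.
\end{proof}

\section{The asymptotic existence of Hadamard matrices}\label{sec:main}
\subsection{The recursion}

The product rule does not increase the size. Hence a smooth length is no more
expensive than its factors, provided that it is accompanied by a large enough
power of $2$.

\begin{lemma}\label{lem:cheap}
Let $\ell\ge1$ be an integer and put $t=T(\ell)$. Let $s<2^V$ be a
$(2^\ell-1)$-smooth number. Then $\tau(2^vs)\le t$ for every integer
$v\ge2tV/\ell$.
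\end{lemma}

\begin{proof}
Write $s=f_1\cdots f_j$ with $1\le f_i<2^\ell$ and with $j\ge1$ minimal. The
product of any two factors is at least $2^\ell$, since otherwise they could be
merged. Hence $\ell\lfloor j/2\rfloor<V$, and so $j-1<2V/\ell$.

Each $f_i$ is the length of a complementary matrix of size $k=2^t$. Applying
Proposition~\ref{prop:product} $j-1$ times, we obtain one of size $k$ and length
$2^{t(j-1)}s$. Since $t(j-1)\le v$ and $k$ is even,
Lemma~\ref{lem:basic}~(3) supplies the remaining factors of $2$.
\end{proof}

With $A$ as in Proposition~\ref{prop:smooth}, define
$$f(L)=\lceil1+A\log(2L)\rceil.$$

\begin{proposition}\label{prop:rec}
Let $L\ge2$, and put $\ell=f(L)$ and $t=T(\ell)$. Then
$$T(L)\le4(1+hr)\,t,\qquad\text{where}\quad
r=\left\lceil\frac{\log L}{\log\big(1+\ell/(4t)\big)}\right\rceil.$$
\end{proposition}

\begin{proof}
Define integers $v_i$ by
$$v_0=\ell,\qquad v_{i+1}=v_i+\Big\lfloor\frac{\ell v_i}{2t}\Big\rfloor.$$
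We have $\ell\ge8$, and $t\le4\ell$ by Corollary~\ref{cor:sum}~(2). So
$\ell v_i/(2t)\ge1$, and the integer part is at least half of this number. Thus
$v_{i+1}\ge(1+\ell/(4t))\,v_i$, and therefore $v_r\ge L$.

Let $1\le m<2^L$. Cutting the binary expansion of $m$ at the places $v_i$, we
write
$$m=m'+\sum_{i=0}^{r-1}2^{v_i}n_i,\qquad 0\le m'<2^\ell,\quad
0\le n_i<2^{v_{i+1}-v_i}.$$
If $m'\neq0$, then $\tau(m')\le t$ by the definition of $t$.

The number $y=2^\ell-1$ is at least $(2L)^A$, and $n_i<2^L$. By
Proposition~\ref{prop:smooth}, each nonzero $n_i$ is a sum of at most $h$
$y$-smooth numbers $s$. Each of these is less than $2^V$, where
$V=v_{i+1}-v_i\le\ell v_i/(2t)$. So $\tau(2^{v_i}s)\le t$ by
Lemma~\ref{lem:cheap}.

We have expressed $m$ as a sum of at most $1+hr$ positive integers on which
$\tau$ is at most $t$. By Corollary~\ref{cor:sum}~(1),
$1+\tau(m)\le2(1+hr)(t+1)\le4(1+hr)\,t$.
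\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
There is an absolute constant $C\ge2$ such that for all integers $m\ge3$ and
$$t\ge C^{\log^*m}\log\log m$$
there is a complementary matrix of size $2^t$ and length $m$. Consequently there
is a Hadamard matrix of order $2^tm$.
\end{theorem}

\begin{proof}
We apply Proposition~\ref{prop:rec} twice. First we insert the bound
$T(\ell)\le4\ell$. It gives $r\ll\log L$, and since $\ell\ll\log L$ we obtain
\begin{equation}\label{eq:first}
T(L)\ll(\log L)^2\qquad(L\ge2).
\end{equation}

Next choose $L_0>2$ such that, for all $L\ge L_0$, the number $\ell=f(L)$
satisfies
$$\ell<L,\qquad 4T(\ell)\le\sqrt\ell,\qquad f(\ell)\le\log L.$$
The middle condition can be met because of \eqref{eq:first}. For $L\ge L_0$ we
now have
$$r\le1+\frac{2\log L}{\log\ell}\le\frac{3\log L}{\log\ell}.$$
Put $g(L)=T(L)/\log L$. Proposition~\ref{prop:rec} becomes
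$$g(L)\le C_1\,g(f(L))\qquad(L\ge L_0),$$
where $C_1=4(1+3h)$.

Starting from $L$, at most $2\log^*L$ applications of $f$ lead into the interval
$[2,L_0)$, on which $g$ is bounded. Hence
$$T(L)\ll C_1^{\,2\log^*L}\log L\qquad(L\ge2).$$
Given $m\ge3$, take $L=\lfloor\log m\rfloor+1$. Then $m<2^L$, $L\le m$ and
$\log L\le3\log\log m$. As $\log^*m\ge1$, we conclude that
$\tau(m)\le C^{\log^*m}\log\log m$ for a suitable constant $C$. The theorem now
follows from Lemma~\ref{lem:basic}~(1) and (2).
\end{proof}

The factor $C^{\log^*m}$ grows more slowly than every iterated logarithm. In
particular, the theorem contains the following answer to the problem stated in
the Introduction.

\begin{corollary}
For every $b>0$ there is a constant $a$ such that a Hadamard matrix of order
$2^tm$ exists for all $m\ge1$ and all integers $t\ge a+b\log m$.
\end{corollary}

\begin{remark}\label{rem:source}
The factor $\log\log m$ comes from the factor $k$ in the length $kmn$ of
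Proposition~\ref{prop:product}. Long products are divisible by a high power of
$2$, so the binary digits of $m$ have to be treated in $r$ separate blocks. A
product rule with length $mn$ and unchanged size would make a single block
sufficient, and the same argument would then give $t\le C^{\log^*m}$.
\end{remark}

\subsection{The gaps between Hadamard orders}

For $n\ge3$ set $\Delta(n)=(\log n)^{C^{\log^*n}}$, with $C$ as in
Theorem~\ref{th:main}.

\begin{corollary}\label{cor:gaps}
For every $n\ge3$ there is a Hadamard matrix of order $n+d$ for some integer $d$
with $0\le d<\Delta(n)$.
\end{corollary}

\begin{proof}
Put $t=\lfloor C^{\log^*n}\log\log n\rfloor\ge1$, so that $2^t\le\Delta(n)$. We
have $\tau(m)\le t$ for all $m\le n$. This follows from the bound on $\tau(m)$ in
the proof of Theorem~\ref{th:main} when $m\ge3$, and from $\tau(m)\le1$ when
$m\le2$. Now take $m=\lceil n/2^t\rceil$ and apply Lemma~\ref{lem:basic}.
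\end{proof}

Let $D(n)$ be the largest determinant of an $n\times n$ matrix with entries
$\pm1$. Hadamard \cite{Had} showed that $D(n)\le n^{n/2}$. The argument with
complementary minors used by Brent-Osborn \cite{BO} turns
Corollary~\ref{cor:gaps} into a lower bound. The earlier unconditional bounds of
this type have a power of $n$ in place of $\Delta(n)$.

\begin{corollary}
For all sufficiently large $n$ we have $D(n)\ge n^{(n-\Delta(n))/2}$.
\end{corollary}

\begin{proof}
Let $H$ be a Hadamard matrix of order $N=n+d$ with $0\le d<\Delta(n)\le n$.
Since $H$ is invertible, it has a nonsingular $d\times d$ submatrix $B$, and
$|\det B|\ge1$. We have $|\det H|=N^{N/2}$ and $H^{-1}=N^{-1}H^T$. By Jacobi's
identity, the $n\times n$ minor complementary to $B$ has absolute value
$$N^{N/2}\,N^{-d}\,|\det B|\ge N^{(n-d)/2}\ge n^{(n-\Delta(n))/2}.\qedhere$$
\end{proof}

\begin{thebibliography}{CHK}

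\bibitem[ABS]{ABS} M. Atiyah, R. Bott and A. Shapiro, {\em Clifford modules},
Topology {\bf 3} (1964), suppl. 1, 3--38.

\bibitem[BO]{BO} R. Brent and J. Osborn, {\em General lower bounds on maximal
determinants of binary matrices}, Electron. J. Combin. {\bf 20} (2013), no. 2,
P15.

\bibitem[Cr]{Cr} R. Craigen, {\em Signed groups, sequences, and the asymptotic
existence of Hadamard matrices}, J. Combin. Theory Ser. A {\bf 71} (1995),
241--254.

\bibitem[CHK]{CHK} R. Craigen, W. Holzmann and H. Kharaghani, {\em On the
asymptotic existence of complex Hadamard matrices}, J. Combin. Des. {\bf 5}
(1997), 319--327.

\bibitem[dL]{dL} W. de Launey, {\em On the asymptotic existence of Hadamard
matrices}, J. Combin. Theory Ser. A {\bf 116} (2009), 1002--1008.

\bibitem[DS]{DS} S. Drappeau and X. Shao, {\em Weyl sums, mean value estimates,
and Waring's problem with friable numbers}, Acta Arith. {\bf 176} (2016),
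249--299.

\bibitem[DJ]{DJ} C. Du and Y. Jiang, {\em Golay complementary sequences of
arbitrary length and asymptotic existence of Hadamard matrices}, preprint, 2024.

\bibitem[GS]{GS} A. Geramita and J. Seberry, {\em Orthogonal designs: quadratic
forms and Hadamard matrices}, Marcel Dekker, 1979.

\bibitem[Gol]{Gol} M. Golay, {\em Complementary series}, IRE Trans. Inform.
Theory {\bf 7} (1961), 82--87.

\bibitem[Had]{Had} J. Hadamard, {\em R\'esolution d'une question relative aux
d\'eterminants}, Bull. Sci. Math. {\bf 17} (1893), 240--246.

\bibitem[Har]{Har} A. Harper, {\em Minor arcs, mean values, and restriction
theory for exponential sums over smooth numbers}, Compos. Math. {\bf 152}
(2016), 1121--1158.

\bibitem[Liv]{Liv} I. Livinskyi, {\em Asymptotic existence of Hadamard
matrices}, M.Sc. thesis, University of Manitoba, 2012.

\bibitem[Na]{Na} M. Nathanson, {\em Additive number theory: the classical
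bases}, Graduate Texts in Mathematics {\bf 164}, Springer, 1996.

\bibitem[Pal]{Pal} R. Paley, {\em On orthogonal matrices}, J. Math. and Phys.
{\bf 12} (1933), 311--320.

\bibitem[Seb]{Seb} J. Seberry Wallis, {\em On the existence of Hadamard
matrices}, J. Combin. Theory Ser. A {\bf 21} (1976), 188--195.

\bibitem[SH]{SH} N. Suehiro and M. Hatori, {\em $N$-shift cross-orthogonal
sequences}, IEEE Trans. Inform. Theory {\bf 34} (1988), 143--146.

\bibitem[TL]{TL} C.-C. Tseng and C. Liu, {\em Complementary sets of sequences},
IEEE Trans. Inform. Theory {\bf 18} (1972), 644--652.

\bibitem[W]{W} W. Wang, {\em Double affine Hecke algebras for the spin symmetric
group}, Math. Res. Lett. {\bf 16} (2009), 1071--1085; arXiv:math/0608074.

\end{thebibliography}

\end{document}
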